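\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
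\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Navier-Stokes with white noise initial data]{Almost sure global solutions of the 2d Navier-Stokes equations with white noise initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the 2d Navier-Stokes equations when the initial velocity is a divergence free white noise of small, fixed amplitude. These data are scale invariant in law, and almost surely they lie outside $H^{-1}$ and outside every critical space. On the torus we show that the solutions with mollified data converge, with no renormalization and no attenuation of the noise, to a global solution that does not depend on the mollifier. On the plane we obtain a homogeneous, isotropic and statistically self-similar solution whose mean energy is exactly $c/t$.
\end{abstract}
\maketitle

\section{Introduction}

We study the Cauchy problem for a viscous incompressible fluid in two dimensions,
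\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_tu=\Delta u-\PP\nabla\cdot(u\otimes u),\qquad x\in\T^2\text{ or }\R^2,\ t>0,\\
\nabla\cdot u=0,\\
u(0)=u_0,
\end{array}\right.
\end{equation}
where $\PP$ is the Leray projection. The equations are invariant under the scaling
\begin{equation}\label{scaling}
u(t,x)\mapsto\mu\,u(\mu^2t,\mu x),\qquad\mu>0,
\end{equation}
and so are the \emph{critical} spaces of initial data
\[
L^2\hookrightarrow\dot B^{-1+2/p}_{p,q}\hookrightarrow BMO^{-1}\hookrightarrow\dot B^{-1}_{\infty,\infty},\qquad 2\le p,q<\infty,
\]
the last of which is the largest. Global well-posedness in $L^2$ is classical. Gallagher and Planchon \cite{GP} extended it to large data in the second space, and Koch and Tataru \cite{KT} treated small data in the third.

Random data can be rougher, as Bourgain \cite{Bo} and Burq and Tzvetkov \cite{BT} discovered for dispersive equations. Nahmod, Pavlovi\'c and Staffilani \cite{NPS} constructed global weak solutions of the Navier-Stokes equations for randomized data in $H^{-\alpha}(\T^d)$, with $\alpha<1/2$ if $d=2$ and $\alpha<1/4$ if $d=3$. They write $u=e^{t\Delta}u_0+w$ and prove energy bounds for $w$. Wang and Wang \cite{WW} reached $\alpha\le1/2$, and Du and Zhang \cite{DZ} reached all $\alpha<1$; see also \cite{DC,LW}. For a general class of equations with the scaling \eqref{scaling}, Chevyrev and Mirsajjadi \cite{CM1,CM2} proved local well-posedness for random fields in the corresponding range. All of these results are \emph{sub-critical in the probabilistic sense}: the data almost surely have H\"older regularity above $-1$, and the nonlinearity becomes negligible at small scales.

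The Gaussian field at the end of this range is
\begin{equation}\label{data}
u_0=\eps\,\PP\xi,
\end{equation}
where $\xi$ is a vector valued white noise. It gives the same mean energy to every Fourier mode, and on $\R^2$ its law is invariant under \eqref{scaling}. Thus $\eps$ plays the role of a Reynolds number, the same at every scale. (It is the velocity that is white. The enstrophy measure used in \cite{DPD} is one derivative smoother.) Almost surely $u_0\notin H^{-1}(\T^2)$, and $\sqrt t\,\|e^{t\Delta}u_0\|_{L^\infty}$ grows like $\eps\sqrt{\log(1/t)}$ as $t\to0$. So $u_0$ belongs to no critical space, however small $\eps$ is. Critical white noise data have been studied for scalar reaction-diffusion equations by Gabriel, Rosati and Zygouras \cite{GRZ} and by Castillo and Dunlap \cite{CD}, in a regime where the coupling tends to zero logarithmically with the mollification scale.

In this paper we solve \eqref{NS} globally with the data \eqref{data} for a {\bf fixed} small $\eps$. The nonlinear part $u-e^{t\Delta}u_0$ of the solution has the same order $t^{-1/2}$ as the linear part. On the plane the solution is a two-dimensional example of a self-similar homogeneous statistical solution, a notion that goes back to Foias and Temam \cite{FT}.

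The difficulty is that at every scale the local Reynolds number is large on a positive fraction of space. No expansion in $\eps$ applies there, and since the energy is critical, such a region might survive to ever larger scales by drawing energy from its surroundings. We rule this out as follows. A stopping time argument partitions the initial plane into $M$ squares, on each of which the solution is small, of size $\eta$, in a frame that moves with the fluid. We remove the small scales on each square and obtain a field $W$ of finite energy. Each square feeds only $O(\eta^{5/2})$ energy into $W$. On the other hand, a typical subdivision in the partition is needed only if $W$ dissipates energy $c\eta^2$ nearby, or if the noise is atypical nearby. A large partition therefore requires atypical noise on a positive fraction of its squares, and a Peierls argument gives exponential tails for $M$. Here ``typical'' is defined through the same problem on a smaller torus, so the proof is an induction on the mollification scale. The tail bound controls the sensitivity of the solution to its data, and Gaussian isoperimetry then closes the induction.

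Several ingredients have precedents. The splitting into a small field and a field of finite energy is due to Calder\'on \cite{Ca} and also underlies \cite{GP,NPS}. Frames that follow a mollified flow were used by Vasseur \cite{Va}. Lemma \ref{stopping} is a variant of the mesh closure estimate of Binev, Dahmen and DeVore \cite{BDD}. Combining sensitivity estimates with concentration of measure is a standard method in stochastic homogenization \cite{GNO}; compare also \cite{CM2}.

\subsection{Organization of the paper}
Section \ref{sec-notation} contains the notation and the main results, and Section \ref{sec-local} some interior estimates. In Section \ref{sec-diff} we study the equation for the difference of two solutions. The main deterministic estimate is proved in Section \ref{sec-energy}, and the induction is carried out in Section \ref{sec-prob}. In Section \ref{sec-uniq} we compare different mollifications. Section \ref{sec-main} completes the proofs of the theorems.

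\section{Notation and the statement of the main results}\label{sec-notation}

\subsection{Notation}
\begin{itemize}
\item We take $\T^2=(\R/128\Z)^2$; by \eqref{scaling} the period is immaterial. On a torus, $|x-y|$ is the distance, solutions have mean zero, and $\PP$ also removes the mean. We write $B_r=B(0,r)$.

\item For an open set $B$, omitted when it is the whole torus,
\[
\|f\|_{-k,B}=\sup_{\zeta\in C^\infty_c(B),\ \|\zeta\|_{C^k}\le1}\int f\zeta,\qquad
[f]_{t,B}^2=\sup_y\int_{B(y,\sqrt t)\cap B}\big(|\nabla f|^2+t^{-1}|f|^2\big).
\]

\item Let $a^\perp=(-a_2,a_1)$ and $\omega=\curl u=\nabla^\perp\cdot u$. The \emph{stress} $S(a)$ is the symmetric part of $a^\perp\otimes a$, and $S(a,b)$ is the associated symmetric bilinear form. Note that $S(a^\perp)=-S(a)$. The vorticity equation reads
\begin{equation}\label{vort}
(\partial_t-\Delta)\omega=-u\cdot\nabla\omega=\nabla^2:S(u).
\end{equation}
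A \emph{local solution} is a smooth divergence free field satisfying \eqref{vort} on a cylinder $[0,T]\times B$. For divergence free $b$, expanding both sides gives
\begin{equation}\label{galilei}
2\nabla^2:S(b,\nabla^\perp\phi)=2\nabla^2:(\phi\nabla b)-\Delta(b\cdot\nabla\phi).
\end{equation}

\item For a matrix field $F$ we put $\cR F=\Delta^{-1}\nabla^2:F$ and $\cD F(t)=\int_0^te^{(t-s)\Delta}\nabla^\perp\cR F(s)\,ds$. Then \eqref{NS} becomes $u=e^{t\Delta}u_0+\cD S(u)$. The kernel of $e^{t\Delta}\nabla^\perp\cR$ is $O((\sqrt t+|x|)^{-3})$, and $\|\cR F\|_{-k-1}\le C\|F\|_{-k}$.

\item We fix a radial $\varphi\in C_c^\infty(B_1)$ with integral one, and write $\varphi_r=r^{-2}\varphi(\cdot/r)$. Let $\cK$ be the solution of $\Delta\cK=\delta-\varphi$ supported in $B_1$.

\item $\cM$ is the Hardy-Littlewood maximal operator.

\item We fix $\theta=1/50$ and $\sigma=10^{-4}$. Two more absolute constants, $\kappa$ and $K$, are fixed in Lemma \ref{pointwise} and Proposition \ref{linear}. A small threshold $\eta$ is chosen after these, and $\eps$ is chosen last. Unless we say otherwise, constants $c,C$ and those implicit in $\lesssim$ and $\sim$ do not depend on $\eta$ or $\eps$.
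\end{itemize}

\subsection{A general concentration bound}
Let $\xi$ be an $\R^2$-valued white noise on a probability space $(\Omega,\Prob)$, that is, the centered Gaussian distribution with $\E\langle\xi,\zeta\rangle^2=\|\zeta\|_{L^2}^2$. By the Gaussian isoperimetric inequality \cite{Bor},
\begin{equation}\label{borell}
\Prob(\xi\in E)\ge\tfrac14\quad\Longrightarrow\quad\Prob\big(\dist_{L^2}(\xi,E)>1+z\big)\le e^{-z^2/2},\qquad z\ge0.
\end{equation}
We use it in the following form, in which only the first moment of $B$ appears.

\begin{lemma}\label{twopoint}
Let $F$ and $A,B\ge0$ be measurable functions such that
\[
|F(\xi)-F(\xi')|\le A(\xi)B(\xi')\|\xi-\xi'\|_{L^2}\qquad\text{whenever }\xi-\xi'\in L^2.
\]
Then $\|F-\E F\|_{L^q(\Omega)}\le C_q\|A\|_{L^{2q}(\Omega)}\,\E B$ for $1\le q<\infty$.
\end{lemma}

\begin{proof}
Let $m$ be a median of $F$. The sets $E_\pm=\{B\le4\E B,\ \pm(F-m)\le0\}$ have probability at least $1/4$, and $\pm(F(\xi)-m)\le4A(\xi)\,\E B\,\dist_{L^2}(\xi,E_\pm)$. Now use \eqref{borell} and H\"older's inequality.
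\end{proof}

\subsection{Our randomization setup}
A \emph{mollifier} is a radial function $\varrho\in C_c^\infty(B_1)$ with integral one. We fix an arbitrary upper bound for $\|\varrho\|_{C^6}$ and consider all mollifiers that obey it. Constants in Sections \ref{sec-prob}--\ref{sec-main}, including $\eps_0$ below, may depend on this bound. For $0<\lambda\le1$ let $u^\lambda$ be the global smooth solution of \eqref{NS} on $\T^2$ with
\[
u^\lambda(0)=\eps\,\varrho_\lambda*\PP\xi .
\]

\subsection{Main results}

\begin{definition}\label{def-sol}
A \emph{global solution} of \eqref{NS} is a continuous divergence free field $u(t,x)$, $t>0$, smooth in $x$, such that
\begin{equation}\label{duhamel}
u(t)=e^{(t-s)\Delta}u(s)-\int_s^te^{(t-\tau)\Delta}\PP\nabla\cdot(u\otimes u)(\tau)\,d\tau,\qquad0<s<t,
\end{equation}
and $u(t)\to u_0$ in the sense of distributions as $t\to0$.
\end{definition}

\begin{theorem}[Existence and uniqueness of the limit on $\T^2$]\label{main1}
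There is $\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$. As $\lambda\to0$, the solutions $u^\lambda$ converge locally uniformly on $(0,\infty)\times\T^2$, in probability, and almost surely along $\lambda=2^{-n}$. The limit $u$ does not depend on the mollifier, and almost surely it is a global solution of \eqref{NS} with $u_0=\eps\PP\xi$.

The same holds for the data $u_0=f+\eps\PP\xi$ and their mollifications, where $f\in L^2(\T^2)$ is any deterministic divergence free field of mean zero.
\end{theorem}

\begin{theorem}[A self-similar solution on $\R^2$]\label{main2}
Let $0<\eps\le\eps_0$, and let $\xi$ be a white noise on $\R^2$. Restrict $\xi$ to a square centered at the origin and regard this square as a torus. As the square increases to $\R^2$, the solutions of Theorem \ref{main1} converge in probability, locally uniformly, to a global solution $u$ on $\R^2$ with $u_0=\eps\PP\xi$. The law of $u$ is invariant under translations, rotations and the scaling \eqref{scaling}. Moreover,
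\begin{equation}\label{law}
\E|u(t,x)|^2=\frac{c_1(\eps)}t,\qquad\E|u(t,x)-e^{t\Delta}u_0(x)|^2=\frac{c_2(\eps)}t,\qquad0<c_1(\eps),c_2(\eps)<\infty .
\end{equation}
On $\T^2$ the relations \eqref{law} hold asymptotically as $t\to0$.
\end{theorem}

\begin{remark}
Uniqueness refers to the limit of the approximations. For rough data, smoothness at positive times does not in general imply uniqueness \cite{MNY}. We prove nothing for large $\eps$. The simulations of Chasnov \cite{Ch} show a critical Reynolds number above which the Reynolds number of a decaying planar flow grows in time, which suggests that some restriction on $\eps$ is needed.
\end{remark}

\section{Interior estimates}\label{sec-local}

The estimates of this section use only the vorticity equation, so they can be applied in accelerated frames.

\begin{lemma}\label{caloric}
Let $d\le1$, and let $h$ be smooth and divergence free on $[0,T]\times B(x,2d)$. Suppose that $\curl h$ solves the heat equation and vanishes at $t=0$. Then
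\[
|\nabla^jh|\le C_jd^{-7-j}\sup_t\|h(t)\|_{-5,B(x,2d)}\qquad\text{on }[0,T]\times B(x,d).
\]
\end{lemma}

\begin{proof}
Rescale to $d=1$ and extend $\curl h$ by zero to $t<0$. Interior regularity for the heat equation bounds all derivatives of $\curl h$. Interior regularity for $\Delta h=\nabla^\perp\curl h$ then gives the claim.
\end{proof}

\begin{lemma}\label{smoothing}
If $u$ is a local solution on $[0,1]\times B_1$ with $\|u\|_{L^2_tH^1_x}\le A$, then $|\nabla^j\omega|\le C_jA(1+A)^{C_j}$ on $[\frac12,1]\times B_{1/2}$.
\end{lemma}

\begin{proof}
Suppose that $\|u\|_{L^2H^{j+1}}\le A_j$ on some cylinder. Let $\chi$ be a cutoff vanishing near its parabolic boundary, and let $N$ be the norm of $\chi^2\nabla^j\omega$ in $L^\infty L^2\cap L^2H^1\subset L^6L^3$. Differentiate \eqref{vort} $j$ times and test with $\chi^4\nabla^j\omega$. After integrating the transport term by parts, the nonlinear terms with at most one derivative on $u$ are bounded by
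\[
C\|u\|_{L^2W^{j,4}}\|\nabla^j\omega\|_{L^2L^2}^{1/2}\|\chi^2\nabla^j\omega\|_{L^6L^3}^{3/2}\lesssim A_j^{3/2}N^{3/2}.
\]
The other nonlinear terms are bounded by $C\|u\|^2_{L^2W^{j,4}}N$. Hence $N^2\lesssim A_j^2+A_j^{3/2}N^{3/2}+A_j^2N$, and $N\lesssim A_j+A_j^3$. Elliptic regularity gives the same bound for $u$ in $L^2H^{j+2}$ on a smaller cylinder. We conclude by induction and Sobolev embedding.
\end{proof}

At distance one from the boundary, a local solution satisfies
\begin{equation}\label{highpart}
u-\varphi*u=\nabla^\perp\cK*\omega,\qquad\partial_t(u-\varphi*u)=\nabla^\perp\cK*\dv(\nabla\omega-u\omega).
\end{equation}
Splitting the kernel at radius $\sqrt t\le1$, we also have
\begin{equation}\label{logCZ}
|\nabla^2\cK*f(x)|\lesssim\log(e/t)\|f\|_{L^\infty(B(x,1))}+\sqrt t\,\|\nabla f\|_{L^\infty(B(x,1))}.
\end{equation}

\begin{lemma}\label{pointwise}
There is $\kappa\in(0,\sigma)$ with the following property. Let $\eta\le1$, and let $u$ be a local solution on $[0,1]\times B_{40}$ with
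\begin{equation}\label{R12}
\sup_t\|u(t)\|_{-5,B_{40}}\le\eta,\qquad\int_0^1t^\kappa[u(t)]^2_{t,B_{40}}\,dt\le\eta^2 .
\end{equation}
Then on $B_{35}$ we have $|\nabla^ju|\lesssim\eta\,t^{-\frac{1+j}2-\sigma}$ for $j\le3$, and $|\nabla^ju|\le C_j\eta$ for all $j$ when $t\ge1/8$.
\end{lemma}

\begin{proof}
Lemma \ref{smoothing}, rescaled to the cylinders $[t/2,t]\times B(y,\sqrt{t/2})$, gives $|\nabla^j\omega|\le C_j\eta\,t^{-1-j/2-C_j\kappa}$ on $B_{39}$. The constants in the exponents do not depend on $\kappa$. All derivatives of $\varphi*u$ are $O(\eta)$, so \eqref{highpart} and \eqref{logCZ} give $|\nabla^ju|\lesssim_j\eta\,t^{-(1+j)/2-C_j\kappa}$ on $B_{38}$ for $j\ge1$.

Next, $\|u(t)\|_{L^\infty(B_{37})}\lesssim[u(t)]_{t,B_{40}}+\sqrt t\,\|\nabla u(t)\|_{L^\infty(B_{38})}$, so that $\int_{t/2}^t\|u\|^2_{L^\infty(B_{37})}\lesssim\eta^2t^{-C\kappa}$. In particular $|u|\lesssim\eta\,t^{-1/2-C\kappa}$ on $B_{37}$ at some time in $[t/2,t]$. Integrating the second identity in \eqref{highpart} from that time, with the help of \eqref{logCZ}, gives the same bound on $B_{35}$ at time $t$. It remains to choose $\kappa$ small.
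\end{proof}

\section{The difference equation}\label{sec-diff}

The difference of two solutions solves the linearization of \eqref{NS} around their average. We therefore study
\begin{equation}\label{diff}
w=\cD\big(2S(b,w)+G\big)\qquad\text{on }[0,T],
\end{equation}
on a torus of period at least $128\sqrt T$. Here $b$ and $G$ are smooth and $\dv b=0$. Our fields $b$ will be large somewhere at every time, so Gronwall's lemma with a spatial supremum loses too much. We measure $b$ along paths instead.

\subsection{A weighted energy estimate}
A \emph{path} $\Gamma$ on $[s,T]$, $s>0$, from $y_0$ to $y_n$ is a piecewise constant function that jumps from $y_{i-1}$ to $y_i$ at time $t_i$, where $s\le t_1\le\dots\le t_n\le T$. We set
\[
J(\Gamma)=\sum_i\log\Big(1+\frac{|y_i-y_{i-1}|}{\sqrt{t_i}}\Big),\qquad|\Gamma|=\log\frac Ts+J(\Gamma).
\]
Note that $J(\Gamma)\ge\log(1+|y_i-y_n|/\sqrt T)$ for every $i$. With $e_b=|\nabla b|^2+t^{-3/2}|b|$, define
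\[
g^0_b(t,x)=\int_{B(x,\sqrt t)}e_b(t,y)\,dy,\qquad g_b(t,x)=\int\Big(1+\frac{|x-y|}{\sqrt t}\Big)^{-2-\sigma/2}e_b(t,y)\,dy .
\]

\begin{definition}
Let $A\ge1$. The field $b$ is \emph{$A$-controlled at $(T,x_0)$} if
\[
K\int_s^Tg_b(t,\Gamma(t))\,dt\le\log A+\sigma|\Gamma|
\]
for every $s\in(0,T)$ and every path on $[s,T]$ ending at $x_0$. Given $(T,x_0)$, we write $\varpi(x)=(1+|x-x_0|/\sqrt T)^{-1}$.
\end{definition}

By convexity, the average of two $A$-controlled fields is $A$-controlled. A field that is $A$-controlled at $(1,x_0)$ is $AT^{-\sigma}$-controlled at $(T,x_0)$ for $T\le1$. To verify the definition it suffices to estimate $g^0_b$.

\begin{lemma}\label{envelope}
If $\int_s^Tg_b^0(t,\Gamma)\,dt\le a+a'|\Gamma|$ for all paths ending at $x_0$, then $\int_s^Tg_b(t,\Gamma)\,dt\lesssim a+a'(1+|\Gamma|)$ for all such paths.
\end{lemma}

\begin{proof}
Let $r(t)$ be the power of two in $(\sqrt t/2,\sqrt t]$. Then $g_b(t,x)\lesssim\sum_{z\in\Z^2}(1+|z|)^{-2-\sigma/2}g_b^0(t,x+r(t)z)$. Let $\Gamma_z$ be the path $\Gamma+rz$, followed by a final jump to $x_0$. It satisfies $|\Gamma_z|\lesssim(1+|\Gamma|)\log(2+|z|)$. Apply the hypothesis to $\Gamma_z$ and sum over $z$.
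\end{proof}

\begin{proposition}\label{linear}
If $K$ is a large enough absolute constant, the following holds. Let $b$ be $A$-controlled at $(T,x_0)$, and let $\frac12\le\beta\le2-\sigma$. Then the solution of \eqref{diff} satisfies
\[
t\int\varpi^\beta|w(t)|^2\lesssim A\int_0^t\Big(\frac Ts\Big)^{2\sigma}s\int\varpi^{\beta-\sigma}|G(s)|^2\,dx\,ds,\qquad0<t\le T .
\]
\end{proposition}

\begin{proof}
Write $g=g_b$ and define a weight by
\[
\log\rho(s,x)=\sup_\Gamma\Big\{K\int_s^Tg(t,\Gamma(t))\,dt-\beta J(\Gamma)\Big\},
\]
where $\Gamma$ runs over the paths on $[s,T]$ from $x$ to $x_0$. A path may wait at $x$ or jump at once. Together with the hypothesis, this gives
\begin{equation}\label{weight}
\varpi^\beta\le\rho(s,\cdot)\le A\Big(\frac Ts\Big)^\sigma\varpi^{\beta-\sigma},\qquad
\frac{\rho(s,x)}{\rho(s,y)}\le\Big(1+\frac{|x-y|}{\sqrt s}\Big)^\beta,\qquad\partial_s\rho\le-Kg\rho .
\end{equation}
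Time derivatives are understood as measures. To exploit the divergence form of \eqref{diff}, we introduce
\[
I(t,x)=\int_0^t\fint_{B(x,\sqrt s)}|2S(b,w)+G|\,dy\,ds,\qquad N_1=t\int\rho|w|^2,\qquad N_2=\int\rho I^2 .
\]
We estimate $N_1'$ and $N_2'$ at a fixed time, which we rescale to $t=1$. Then $|\nabla\rho|\le2\rho$, and both $\rho$ and $g$ vary by a bounded factor on unit balls.

\medskip\noindent{\bf The derivative of $N_1$.}
We pair the equation for $w$ with $\rho w$. The viscous term contributes at most $-\frac34\int\rho|\nabla w|^2+C\int\rho|w|^2$. The other terms are
\begin{multline}\label{terms}
\frac12\int|w|^2b\cdot\nabla\rho-\int\rho\,(w\cdot\nabla b)\cdot w\\
-2\int(b\otimes w):\nabla^2\Delta^{-1}\dv(\rho w)-\int G:\nabla^2\Delta^{-1}\curl(\rho w).
\end{multline}
Tile the torus by squares $B$ of side between $1/4$ and $1/2$. Put $\rho_B=\sup_B\rho$, $k_{BB'}=(1+\dist(B,B'))^{-2-\sigma/2}$ and
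\[
m_B=\rho_B^{1/2}\|w\|_{L^2(B)},\quad n_B=\rho_B^{1/2}\|w\|_{H^1(B)},\quad a_B=\|b\|_{L^1(B)},\quad a_B'=\|\nabla b\|_{L^2(B)} .
\]
The Poincar\'e and Ladyzhenskaya inequalities give
\[
\rho_B^{1/2}\|b\otimes w\|_{L^2(B)}\lesssim a_Bm_B+a_B'n_B,\qquad\int_B\rho|\nabla b||w|^2\lesssim a'_Bm_Bn_B .
\]
Write $\Delta^{-1}f=\cK*f+\Delta^{-1}\varphi*f$. Convolution with $\nabla^2\cK$ is bounded on $L^2$ and has finite range, while $|\nabla^3\Delta^{-1}\varphi|\lesssim(1+|x|)^{-3}$. Since $\dv(\rho w)=w\cdot\nabla\rho$ and $\beta/2\le1-\sigma/2$, we obtain
\[
\|\nabla^2\Delta^{-1}\dv(\rho w)\|_{L^2(B)}\lesssim\rho_B^{1/2}\sum_{B'}k_{BB'}m_{B'} .
\]
The same bound holds for $\curl(\rho w)$, with $n_{B'}$ in place of $m_{B'}$. Also $\sum_Bk_{BB'}(a_B+a_B'^2)\lesssim g$ on $B'$. Hence \eqref{terms} is at most
\begin{multline*}
C\sum_{B,B'}k_{BB'}\Big(m_{B'}(a_Bm_B+a_B'n_B)+n_{B'}\rho_B^{1/2}\|G\|_{L^2(B)}\Big)\\
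\le\frac14\int\rho|\nabla w|^2+C\int\rho\big((1+g)|w|^2+|G|^2\big).
\end{multline*}
For $0<r\le1$, equation \eqref{diff} gives $|\varphi_r*w|\le C_r(1+|\cdot|)^{-3}*I$. This convolution is bounded on $L^2(\rho)$ by \eqref{weight} and Schur's test. Therefore $\int\rho|w|^2\le Cr^2\int\rho|\nabla w|^2+C_rN_2$. Choosing $r$ small, we arrive at
\[
N_1'\le-N_1+C_1N_2+(C-K)\int\rho g|w|^2+C\int\rho|G|^2 .
\]

\medskip\noindent{\bf The derivative of $N_2$.}
We have $\partial_tI\lesssim(g+g^{1/2})\|w\|_{L^2(B(x,1))}+\|G\|_{L^2(B(x,1))}$. So for every $\nu>0$,
\[
N_2'\le\nu(N_1+N_2)+(C_\nu-K)\int\rho gI^2+C_\nu\int\rho\big(g|w|^2+|G|^2\big).
\]

Let $\Lambda=2C_1/\sigma$, $\nu=\min(\sigma/2,1/\Lambda)$ and $N=N_1+\Lambda N_2$. None of the constants so far depends on $K$. For $K$ large, after undoing the scaling,
\[
N'\le\frac\sigma tN+Ct\int\rho|G|^2 .
\]
Since $w$ and $I$ are $O(t)$, we have $t^{-\sigma}N(t)\to0$ as $t\to0$. We integrate and use \eqref{weight}.
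\end{proof}

\begin{corollary}\label{lipschitz}
Let $u,u'$ be smooth solutions that are $A$-controlled at $(1,x_0)$ and bounded by $At^{-1/2-\sigma}\varpi^{-\sigma}$. Then
\[
\int\varpi^{1/2}|u(t)-u'(t)|^2\lesssim A^3t^{-4\sigma}\|u(0)-u'(0)\|_{L^2}^2,\qquad0<t\le1 .
\]
\end{corollary}

\begin{proof}
Let $z=e^{t\Delta}(u(0)-u'(0))$. Then $u-u'-z$ solves \eqref{diff} with $b=(u+u')/2$ and $G=2S(b,z)$. Apply Proposition \ref{linear} with $\beta=1/2$.
\end{proof}

\subsection{Solutions whose data agree in a ball}
Two solutions with the same initial vorticity in a ball differ there by a sub-critical amount. Only one of them has to be controlled.

\begin{proposition}\label{rigidity}
Let $u$ be a local solution on $[0,1]\times B_{30}$, and let $U$ be a smooth solution on $[0,1]\times\T^2$ with the same initial vorticity in $B_{30}$. Suppose that $U$ is $A$-controlled at $(1,x)$ for all $x$, that $\sup_t\|u-U\|_{-5,B_{30}}\le A$, and that on their domains
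\[
|\nabla^ju|,\ |\nabla^jU|\le At^{-\frac{1+j}2-\sigma},\qquad j\le3 .
\]
Then $|u-U|\lesssim A^Ct^{-1/2+\theta}$ on $(0,1]\times B_{25}$.
\end{proposition}

\begin{proof}
Let $w=u-U$ and $t_0=(CA)^{-C}$ with $C$ large. It suffices to prove that $|w|<t^{-1/2+\theta}$ whenever $t\le t_0$ and $|x|\le26-t^\theta$. If not, there is a first time $t>0$ at which equality holds at such a point $x_0$. Put $T=t-t^{1+2\theta}$ and $d=\theta t^{3\theta}/2$. For $s\le T$ the ball $B(x_0,2d)$ lies in $B_{26-s^\theta}$. On this ball we therefore have
\[
|w(s)|\le s^{-1/2+\theta},\qquad|F(s)|\lesssim As^{-1+\theta-\sigma},\qquad\text{where }F=2S(U,w)+S(w).
\]

Let $\chi\in C_c^\infty(B(x_0,d))$ be a standard cutoff equal to one on $B(x_0,d/2)$. Set $w^0=\cD(1_{B(x_0,2d)}F)$ and $w^1=\cD(\chi F)$ on $[0,T]$. Since $\|w^0\|_{-5}\lesssim A$, Lemma \ref{caloric} gives $|w-w^0|\lesssim Ad^{-7}$ on $B(x_0,d)$. The kernel bound gives, everywhere,
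\[
|\chi w^0-w^1|(s,x)\lesssim\int_0^s\int_{\T^2}\frac{d^{-1}|x-y|}{(\sqrt{s-\tau}+|x-y|)^3}\,A\tau^{-1+\theta-\sigma}\,dy\,d\tau\lesssim Ad^{-1}.
\]
Thus $|\chi w-w^1|\lesssim Ad^{-7}$. Now $w^1$ solves \eqref{diff} with $b=U$ and $G=2S(U,\chi w-w^1)+\chi S(w)$. Because $23\theta+\sigma<1/2$, we have $|G(s)|\lesssim A^2s^{-1+2\theta}$. We apply Proposition \ref{linear} at $(T,x_0)$ with $\beta=2-\sigma$. Since $\int\varpi^{2-2\sigma}\lesssim T^{1-\sigma}$, it yields
\[
\|w^1(T)\|_{L^2(B(x_0,\sqrt T))}\lesssim A^{5/2}T^{2\theta-\sigma}.
\]
The same bound holds for $w$, because $\sqrt T\le d/2$ and $\sqrt T\,d^{-7}\lesssim T^{2\theta}$. The inequality $\|f\|_{L^\infty}\lesssim\|f\|_{L^2}^{3/4}\|f\|_{C^3}^{1/4}$, used at scale $\sqrt T$, gives $\sqrt T\,|w(T,x_0)|\lesssim A^3T^{3\theta/2-\sigma}$.

Finally $|\varphi*w|\lesssim A$, and $|\partial_s(w-\varphi*w)|\lesssim A^2s^{-3/2-3\sigma}$ by \eqref{highpart} and \eqref{logCZ}. Hence
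\[
t^\theta=\sqrt t\,|w(t,x_0)|\lesssim A^3t^{3\theta/2-\sigma}+A\sqrt t+A^2t^{2\theta-3\sigma},
\]
which is impossible for $t\le t_0$.
\end{proof}

\section{Energy estimates along paths}\label{sec-energy}

In this section $u$ is a smooth solution on $[0,1]\times\T^2$, and $\eta$ is sufficiently small. The argument is deterministic.

By a \emph{square} we mean a dyadic square $Q\subset\T^2$, with center $x_Q$ and side $\ell_Q\le1/2$. Two squares of a finite partition $\cF$ of $\T^2$ are \emph{neighbors} if their concentric dilates $128Q$ and $128Q'$ meet. The partition is \emph{graded} if the sides of neighbors differ by a factor of at most two. In that case each square has a bounded number of neighbors. We write $\ell(x)$ for the side of the square containing $x$, so that $\#\cF=\int\ell(x)^{-2}dx$.

\begin{definition}\label{def-tame}
A smooth solution $U$ on $[0,1]\times\T^2$ is \emph{tame} if it is $2$-controlled at $(1,x)$ for all $x$, and
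\begin{equation}\label{tame}
|\nabla^jU|\le\eta^2t^{-\frac{1+j}2-\frac\kappa4}\quad(j\le3),\qquad\|U(0)\|_{-2}+\int_0^1\|S(U)\|_{-2}\,dt\le\eta^2 .
\end{equation}
A square $Q$ is \emph{good} if $\ell_Q^2\,\omega(0,x_Q+\ell_Q\,\cdot)$ agrees on $B_{40}$ with the initial vorticity of a tame solution. We set
\[
Y_Q=\|\ell_Q\,u(0,x_Q+\ell_Q\,\cdot)\|_{-2,B_{40}},\qquad
\cN(\cF)=\#\{Q\in\cF:Q\text{ is not good}\}+\eta^{-3}\sum_{Q\in\cF}Y_Q^2 .
\]
\end{definition}

The quantity $\cN(\cF)$ depends only on the initial data.

\begin{theorem}\label{apriori}
There is an absolute constant $C_*\ge1$ such that the following holds. Let $Z\ge0$, and suppose that
\begin{equation}\label{sparse}
\cN(\cF)\le Z+\#\cF/C_*\qquad\text{for every graded partition }\cF .
\end{equation}
Then every path $\Gamma$ on an interval $[s,1]$ satisfies
\[
\int_s^1g_u^0(t,\Gamma(t))\,dt+\sup_{s\le t\le1}\int_{B(\Gamma(t),\sqrt t)}|u(t)|^2\lesssim\eta\,(1+Z+|\Gamma|).
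\]
\end{theorem}

\subsection{Regular squares}
For a square $Q$ of side $\ell$, let $X_Q$ solve $\dot X_Q=(\varphi_\ell*u)(t,X_Q)$ with $X_Q(0)=x_Q$. Then
\[
u^Q(t,y)=\ell\,\big(u(\ell^2t,X_Q(\ell^2t)+\ell y)-\dot X_Q(\ell^2t)\big)
\]
is a local solution on $[0,1]\times B_{40}$. We call these variables the \emph{frame of $Q$}. The cylinder $[0,1]\times\overline{B_a}$ corresponds to the tube
\[
T_Q^a=\{(t,x):0\le t\le\ell^2,\ |x-X_Q(t)|\le a\ell\}.
\]
We call $Q$ \emph{regular} if $u^Q$ satisfies \eqref{R12} and
\begin{equation}\label{R3}
\|u^Q(0)\|_{-2,B_{40}}+\int_0^1\|S(u^Q)\|_{-2,B_{40}}\,dt\le\eta^{3/2}.
\end{equation}
Since $u$ is smooth, $u^Q=O(\ell^2)$ in $L^\infty_tC^1_x$. So all sufficiently small squares are regular.

\begin{lemma}\label{onesquare}
If $Q$ is regular, then $u^Q=h_Q+\nabla^\perp\phi_Q$ on $[0,1]\times B_{18}$ where, with all norms taken on $B_{18}$,
\begin{gather}
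|\nabla^jh_Q|\le C_j\eta,\qquad\|\phi_Q\|_{-3}\lesssim\eta^{3/2},\label{dec1}\\
\int_0^1\big(\|\nabla\phi_Q\|_{-3}+\|(\partial_t-\Delta)\phi_Q\|_{-3}\big)\,dt\lesssim\eta^{3/2}.\label{dec2}
\end{gather}
At $t=0$, \eqref{dec1} also holds with $Y_Q$ in place of $\eta$ and $\eta^{3/2}$. If $Q$ is both regular and good, then
\begin{equation}\label{dec3}
|\phi_Q|+|\nabla\phi_Q|+\sqrt t\,|\nabla^2\phi_Q|\lesssim\eta^{3/2}t^{-\frac12-\frac\kappa4},\qquad\int_0^1\|S(u^Q)\|_{-2}\,dt\lesssim\eta^{19/10}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(B_{21})$ equal one on $B_{20}$, and solve on $\T^2$
\[
(\partial_t-\Delta)\phi_Q=\cR(\chi S(u^Q)),\qquad\phi_Q(0)=\Delta^{-1}\curl(\chi u^Q(0)).
\]
The bounds on $\phi_Q$ in \eqref{dec1} and \eqref{dec2} follow from \eqref{R3} and $\|\nabla e^{t\Delta}f\|_{-3}\lesssim t^{-1/2}\|f\|_{-3}$. On $B_{20}$ the curl of $h_Q=u^Q-\nabla^\perp\phi_Q$ solves the heat equation with zero data, so Lemma \ref{caloric} bounds $h_Q$. At $t=0$ the field $h_Q$ is harmonic in $B_{20}$, and $\|u^Q(0)\|_{-2,B_{40}}\lesssim Y_Q$. This gives the bounds in terms of $Y_Q$.

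Now let $Q$ be good, let $U$ be the corresponding tame solution, and put $w=u^Q-U$. By \eqref{tame} and Duhamel's formula, $\|U(t)\|_{-5}\lesssim\eta^2$. Lemma \ref{pointwise} allows us to apply Proposition \ref{rigidity} with $A\sim1$. Interpolating with the bound on $\nabla^2w$, we get $|w|+\sqrt t\,|\nabla w|\lesssim t^{-1/2+\theta/2-\sigma}$ on $B_{24}$. The left side is also $O(\eta t^{-1/2-\sigma})$, and hence $O(\eta^{9/10}t^{-1/2+\theta/20-\sigma})$. As $\theta/20=10\sigma$, the difference $F=S(u^Q)-S(U)=S(w,u^Q+U)$ satisfies
\[
|F|+\sqrt t\,|\nabla F|\lesssim\eta^{19/10}t^{-1+\sigma}\qquad\text{on }B_{24}.
\]
This proves the second bound in \eqref{dec3}. It also shows that $w^1=\cD(\chi F)$ satisfies $\sqrt t\,|w^1|+t|\nabla w^1|+\|w^1\|_{-5}\lesssim\eta^{19/10}$; for the gradient, split the time integral at $t/2$. By Lemma \ref{caloric}, the field $\nabla^\perp\phi_Q-U-w^1$ and its gradient are $O(\eta^{3/2})$ on $B_{18}$. This bounds $\nabla\phi_Q$ and $\nabla^2\phi_Q$. Finally $|\phi_Q|\lesssim\|\nabla\phi_Q\|_{L^\infty}+\|\phi_Q\|_{-3}$.
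\end{proof}

\subsection{Removing the small scales}
In this subsection and the next, $\cF$ is a graded partition into $M$ regular squares, and
\[
D=\eta^{2/5}M+\cN(\cF).
\]
We shall write $u=W+v$ with $v=\nabla^\perp\phi$. A superscript $Q$ indicates the frame of $Q$: the field $W$ transforms like $u$, while $\phi$, $v$ and matrix fields are multiplied by $1$, $\ell_Q$ and $\ell_Q^2$. Thus $u^Q=W^Q+v^Q$.

We record an elementary fact about trajectories. Suppose that, in the frame of $Q$, a velocity field has norm $O(\eta)$ in $L^1([0,1];L^\infty(B_{a+1}))$, where $a\ge1$. Then
\begin{equation}\label{labels}
\begin{gathered}
\text{its trajectories that meet $T_Q^a$ start in $B(x_Q,(a+1)\ell_Q)$,}\\
\text{and those that start in $Q$ stay in $T_Q^1$ until time $\ell_Q^2$.}
\end{gathered}
\end{equation}
By Lemma \ref{pointwise} this applies to $u$ with $a=5$. Hence $T_Q^5$ and $T_{Q'}^5$ can meet only if $Q$ and $Q'$ are neighbors, and these tubes have bounded overlap. If $f$ is supported in $\bigcup_QT_Q^2$, a partition of unity then gives, at each time $t$,
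\begin{equation}\label{pairing}
\Big|\int f\zeta\Big|\lesssim\sum_{\ell_Q^2\ge t}\ell_Q^2\,\|f(X_Q+\ell_Q\,\cdot)\|_{-k,B_3}\|\zeta(X_Q+\ell_Q\,\cdot)\|_{C^k(B_3)} .
\end{equation}

\begin{lemma}\label{splitting}
There are smooth $\phi$ and $F$, supported in $\bigcup_QT_Q^2$, such that $W=u-\nabla^\perp\phi$ solves
\begin{equation}\label{Weq}
\partial_tW-\Delta W+W\cdot\nabla W+\nabla p=\nabla^\perp\cR F,\qquad\Delta p=2\det\nabla W,
\end{equation}
and the following hold with $v=\nabla^\perp\phi$.
\begin{enumerate}
\item[(i)] For $Q\in\cF$ we have $|\nabla^jW^Q|\le C_j\eta$ and $\|\phi^Q\|_{-3}\lesssim\eta^{3/2}$ on $B_5$, and $|\phi^Q|\lesssim\eta t^{-9/20}$ on $B_4$.
\item[(ii)] The functions
\[
a^Q(t)=\eta^{-1}\|F^Q\|_{-3,B_4}+\eta^{-3/2}\|S(v^Q)\|_{-2,B_4}+\eta^{-2}t^\kappa[v^Q]_{t,B_4}^2
\]
satisfy $\sum_Q\int_0^1a^Q\,dt\lesssim D$.
\item[(iii)] $\sup_t\|W\|_{L^2}^2+\int_0^1\|\nabla W\|_{L^2}^2\,dt\lesssim\eta^2D$.
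\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth cutoff that equals one on $[0,\frac12]\times\overline{B_1}$ and has compact support in $[0,1)\times B_2$. Let $\zeta_Q$ be this cutoff placed in the frame of $Q$. Order $\cF$ and put
\[
\chi_Q=\zeta_Q\prod_{Q'<Q}(1-\zeta_{Q'}),\qquad\chi=\sum_Q\chi_Q=1-\prod_Q(1-\zeta_Q),\qquad\phi=\sum_Q\chi_Q\phi_Q,
\]
where each $\phi_Q$ is expressed in the original variables.

(i) We work on $[0,1]\times B_5$ in the frame of $Q$. On a unit ball around a point of the support of $\zeta_{Q'}$, we have
\[
\nabla^\perp(\phi_{Q'}-\phi_Q)=h_Q-(\ell_Q/\ell_{Q'})h_{Q'}+\ell_Q(\dot X_Q-\dot X_{Q'}).
\]
Testing with a fixed bump function and using \eqref{dec1}, we see that the constant $\ell_Q(\dot X_Q-\dot X_{Q'})$ is $O(\eta)$. It follows that $\phi_{Q'}-\phi_Q$ and all its spatial derivatives are $O(\eta)$ there. It also follows that $\nabla^j\chi_{Q'}$ and $\partial_t\nabla^j\chi_{Q'}$ are bounded. Now
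\[
W^Q=h_Q-\nabla^\perp\Big(\sum_{Q'}\chi_{Q'}(\phi_{Q'}-\phi_Q)-(1-\chi)\phi_Q\Big).
\]
If $t\le1/8$, each point of $B_5$ lies on a trajectory of $u$ that starts in a neighbor $Q'$, and $\zeta_{Q'}=1$ at that point by \eqref{labels}. So $\chi=1$ for these times. If $t\ge1/8$, then $\phi_Q$ and its spatial derivatives are $O(\eta)$ by Lemma \ref{pointwise} and \eqref{dec1}. This proves the bound on $W^Q$, and the bound on $\|\phi^Q\|_{-3}$ follows from \eqref{dec1}. Since $|\nabla\phi^Q|=|u^Q-W^Q|\lesssim\eta t^{-1/2-\sigma}$, mollification at scale $r$ gives $|\phi^Q|\lesssim r\eta t^{-1/2-\sigma}+r^{-5}\eta^{3/2}$ on $B_4$. Take $r=t^{1/12}$.

At $t=0$ the same argument, with the bounds in terms of $Y_Q$, gives $\ell_Q|W(0)|\lesssim\sum Y_{Q'}$ on $Q$, the sum being over the neighbors of $Q$. Hence
\begin{equation}\label{W0}
\|W(0)\|_{L^2}^2\lesssim\sum_QY_Q^2\le\eta^3D .
\end{equation}

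(ii) By \eqref{vort} and \eqref{galilei}, equation \eqref{Weq} holds with
\[
F=S(v)+2\phi\nabla W-(\partial_t\phi+W\cdot\nabla\phi-\Delta\phi)\,\mathrm{Id}.
\]
This expression has the same form in every frame. We have $S(v^Q)=S(u^Q)+O(\eta^2t^{-1/2-\sigma})$ and $[v^Q]_{t,B_4}\le[u^Q]_{t,B_4}+C\eta$. The other terms of $F$ are linear in $\phi$. We estimate the contribution of each $\chi_{Q'}\phi_{Q'}$ in the frame of $Q'$, using (i), \eqref{dec1} and \eqref{dec2}. The result is
\begin{equation}\label{Fbound}
\int_0^1\|F^Q\|_{-3,B_4}\,dt\lesssim\eta^{3/2},
\end{equation}
and $\int_0^1a^Q\lesssim1$ for every $Q$. If $Q$ and all its neighbors are good, then \eqref{dec3} improves this to $\int_0^1a^Q\lesssim\eta^{1/2}+\eta^{2/5}+\eta$. The number of remaining squares is $O(\cN(\cF))$.

(iii) Write $W=\nabla^\perp\psi$. Then $\frac12\frac d{dt}\|W\|_{L^2}^2+\|\nabla W\|_{L^2}^2=-\int\nabla^2\psi:F$. By \eqref{pairing}, (i) and \eqref{Fbound}, the right side has norm $O(\eta^{5/2}M)$ in $L^1(0,1)$. Now use \eqref{W0}.
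\end{proof}

\subsection{A criterion for regularity}
Let $\Phi_t$ be the flow of $W$. It preserves area, and by Lemma \ref{splitting}(i) it satisfies \eqref{labels} with $a=4$. We now show that a square near $x$, of side comparable to $\ell(x)$, is regular unless the quantities in Lemma \ref{splitting}, or the initial data, concentrate along the trajectory of $x$.

Let $\cM^*f(y)$ be the supremum of $r^{-2}|\int f(y+z)\zeta(z/r)\,dz|$ over $r\le50$ and $\zeta\in C^1_c(B_1)$ with $\|\zeta\|_{C^1}\le1$. By Coifman, Lions, Meyer and Semmes \cite{CLMS}, the norm of $\det\nabla W$ in the Hardy space $\mathcal H^1$ is $O(\|\nabla W\|_{L^2}^2)$. Riesz transforms are bounded on $\mathcal H^1$, and $\cM^*$ maps $\mathcal H^1$ to $L^1$ by the atomic decomposition \cite[Chapter III]{St}. Hence
\begin{equation}\label{hardy}
\|\cM^*\nabla^2p\|_{L^1}\lesssim\|\nabla W\|_{L^2}^2 .
\end{equation}
Put $a_Q(t)=\ell_Q^{-2}a^Q(t/\ell_Q^2)$ for $t\le\ell_Q^2$, and $a_Q(t)=0$ afterwards. Let $Y=\sum_Q1_QY_Q/\ell_Q$, and define
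\begin{align*}
H_0&=\eta^{-2}(\cM W(0))^2+\eta^{-3}(\cM Y)^2,\\
H(t,y)&=\eta^{-2}\Big((\cM\nabla W)^2+\cM^*\nabla^2p+\int\frac{t^{\kappa/2}|\nabla W(t,z)|^2}{(\sqrt t+|y-z|)^{2+\kappa}}\,dz\Big)+\sum_Q\frac{\ell_Q^\kappa\,a_Q(t)}{(\ell_Q+|y-X_Q(t)|)^{2+\kappa}} .
\end{align*}
By Lemma \ref{splitting}, \eqref{hardy} and the maximal theorem,
\begin{equation}\label{Hint}
\int_{\T^2}\overline H\lesssim D,\qquad\text{where }\overline H(x)=H_0(x)+\int_0^1H(t,\Phi_t(x))\,dt .
\end{equation}

\begin{lemma}\label{criterion}
Let $P$ be a square of side $R$, and let $x$ satisfy $|x-x_P|\le3R$ and $\ell(x)\sim R$. If $R^2\overline H(x)\le c$ for a sufficiently small constant $c$, then $P$ is regular, and $|X_P(t)-\Phi_t(x)|\le4R$ for $t\le R^2$.
\end{lemma}

\begin{proof}
Rescale so that $R=1$. Write $y=\Phi_t(x)$, $X=X_P$, $d_Q=|y-X_Q|$, $H=H(t,y)$ and $m=\cM\nabla W(t,y)$. Then $\int_0^1H\le c$ and $m^2\le\eta^2H$. At time $t$ we consider only the squares $Q\in\cF$ with $\ell_Q^2\ge t$. If $d_Q\le4\ell_Q$, then $x\in128Q$ by \eqref{labels}, so $\ell_Q\le2\ell(x)\lesssim1$. Call $Q$ \emph{near} if $B(X_Q,3\ell_Q)$ meets $B=B(y,100)$. Near squares thus have $\ell_Q+d_Q\lesssim1$, and all squares have $\ell_Q\lesssim1+d_Q$. Therefore
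\begin{equation}\label{near}
\sum_{Q\text{ near}}\ell_Q^2\lesssim1,\qquad\sum_{Q\text{ near}}\ell_Q^\kappa a_Q+\sum_Q\frac{\ell_Q^2a_Q}{(1+d_Q)^4}\lesssim H .
\end{equation}
By \eqref{pairing} and Lemma \ref{splitting}(i),
\begin{equation}\label{vweak}
\|v\|_{-4,B}\lesssim\eta^{3/2},\qquad\|\phi\|_{L^\infty(B)}\lesssim\eta t^{-9/20}.
\end{equation}
The Sobolev-Poincar\'e inequality on dyadic balls centered at $y$ gives $\|W-W(y)\|_{L^2(B)}\lesssim m$. As long as $|X-y|\le4$, we get $|\dot X-\dot y|\lesssim m+\eta^{3/2}$, and the time integral of this is $O(\eta)$. So $|X-y|\le4$ on $[0,1]$. Up to translation by $X$, we have
\[
u^P=\widetilde W+v,\qquad\widetilde W=W-\dot X,\qquad\|\widetilde W\|_{L^2(B)}\lesssim m+\eta^{3/2}.
\]

\medskip\noindent{\bf The bound \eqref{R3}.}
The squares of $\cF$ that meet $B(x,50)$ have bounded side, so a partition of unity gives $\|u^P(0)\|_{-2,B_{40}}\lesssim Y_P\lesssim\cM Y(x)\le\sqrt c\,\eta^{3/2}$. Next we expand $S(u^P)=S(\widetilde W)+2S(\widetilde W,\nabla^\perp\phi)+S(v)$. We integrate by parts in the middle term and use \eqref{vweak}. For the last term we use \eqref{pairing} and \eqref{near}. This gives
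\[
\|S(u^P)\|_{-2,B_{40}}\lesssim m^2+\eta^3+\eta t^{-9/20}(m+\eta^{3/2})+\eta^{3/2}H .
\]
The time integral is $O(\eta^2+c\eta^{3/2})$.

\medskip\noindent{\bf The second bound in \eqref{R12}.}
The mean square of $f$ on $B(z,\sqrt t)$ is at most $C\log(e/t)\|f\|_{H^1(B(z,1))}^2$. Hence $t^\kappa[\widetilde W]^2_{t,B(X,40)}\lesssim\eta^2H+\eta^3$. A ball of radius $\sqrt t$ that meets $T_Q^2$ at time $t$ lies in $T_Q^4$. Hence
\[
t^\kappa[v]^2_{t,B(X,40)}\lesssim\eta^2\sum_{Q\text{ near}}\ell_Q^{2\kappa}a_Q\lesssim\eta^2H .
\]
The time integrals are $O(c\eta^2+\eta^3)$.

\medskip\noindent{\bf The first bound in \eqref{R12}.}
Testing $u^P$ with $\zeta$ is the same as testing $u(X+\cdot)$ with $\zeta-\varphi\int\zeta$. In view of \eqref{vweak}, it suffices to bound
\[
j(t)=\int W(t,y(t)+z)\cdot\zeta(z)\,dz,\qquad\zeta\in C_c^\infty(B_{50}),\quad\int\zeta=0,\quad\|\zeta\|_{C^5}\le1 .
\]
We can write $\zeta=\dv\Xi$, with $\Xi$ supported in $B_{100}$ and bounded in $C^5$. By \eqref{Weq},
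\[
j'=\int\big(\Delta W-(W-W(y))\cdot\nabla W-\nabla p+\nabla^\perp\cR F\big)(y+z)\cdot\zeta(z)\,dz .
\]
After one integration by parts, the first three terms are $O(m)$, $O(m^2)$ and $O(\cM^*\nabla^2p(y))$. In the fourth, $F$ is paired with $\nabla^2\Delta^{-1}\curl\dv\Xi$, whose derivatives of order $i\le3$ are $O((1+|z|)^{-4-i})$. By \eqref{pairing} and \eqref{near} this term is $O(\eta H)$. Since $|j(0)|\lesssim\cM W(0)(x)\le\sqrt c\,\eta$, we obtain $\sup_t|j|\lesssim\sqrt c\,\eta$.

Taking first $c$ and then $\eta$ small proves that $P$ is regular.
\end{proof}

\subsection{The choice of the partition}

\begin{lemma}\label{stopping}
For every finite family $\mathcal B$ of squares there is a graded partition $\cF$ with $\cF\cap\mathcal B=\emptyset$ and
\[
\#\cF\lesssim1+\int_{\cX}\ell(x)^{-2}\,dx .
\]
Here $\cX$ is a set such that for each $x\in\cX$ some $P\in\mathcal B$ satisfies $|x-x_P|\le3\ell_P$ and $\ell_P\sim\ell(x)$. The constants are absolute.
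\end{lemma}

\begin{proof}
Let $Q(x,r)$ be the square containing $x$ with side in $(r/2,r]$, and let $c_0=10^{-3}$. Start from $r_0\equiv1/2$. If there is a point $x_i$ with $Q(x_i,r_{i-1}(x_i))\in\mathcal B$, put
\[
R_i=r_{i-1}(x_i),\qquad r_i(x)=\min\big(r_{i-1}(x),\ R_i/2+c_0|x-x_i|\big).
\]
These functions are $c_0$-Lipschitz. If $j>i$ and $R_j\ge\frac34R_i$, then $|x_j-x_i|\ge R_i/(4c_0)$. So the balls $B^i=B(x_i,R_i)$ with radii in a given dyadic range have bounded overlap. As $\mathcal B$ is finite, the procedure stops after some number $n$ of steps. Let $r=r_n$, and let $\cF$ consist of the maximal squares among the $Q(x,r(x))$. None of them is in $\mathcal B$.

Each $Q\in\cF$ contains a point where $\ell_Q\le r<2\ell_Q$, so $r\sim\ell$ everywhere. If $Q,Q'$ are neighbors and $\ell_{Q'}\le\ell_Q$, these two points are within $183\ell_Q$ of each other. Then $2\ell_{Q'}>0.8\,\ell_Q$, so $\cF$ is graded.

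Since $r_{i-1}\le R_i+c_0|x-x_i|$, step $i$ increases $\int r^{-2}$ by at most $\int R_i(R_i/2+c_0|z|)^{-3}dz\lesssim1$. Thus
\[
\int r^{-2}\lesssim1+n\lesssim1+\int\sum_i1_{B^i}R_i^{-2}.
\]
On $B^i$ we have $r\le R_i$. Let $\cX$ be the set of $x$ that lie in some $B^i$ with $R_i\le\Lambda r(x)$. By bounded overlap, the last integrand is at most $C(\Lambda^{-2}+1_{\cX})r^{-2}$. For $\Lambda$ a large constant, the first term is absorbed by the left side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
Let $\mathcal B$ consist of the squares $P$ that are not regular, together with those for which $|X_P(t)-\Gamma(t)|\le3\ell_P$ at some time $t\in[s,\ell_P^2]$. This family is finite. Take $\cF$ from Lemma \ref{stopping} and $W$ from Lemma \ref{splitting}. Then $u=W$ on $B(\Gamma(t),\sqrt t)$ for $s\le t\le1$. By Lemma \ref{splitting}(iii) and H\"older's inequality, the quantity to be estimated is at most
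\begin{equation}\label{goal}
C(\eta^2D+V),\qquad V=\int_s^1t^{-2/3}\|W(t)\|_{L^6}\,dt .
\end{equation}

\medskip\noindent{\bf The bound on $V$.}
By the Sobolev and Young inequalities,
\[
V\lesssim\eta\log\frac1s+\eta^{-1/2}\int_{\T^2}\int_0^1t^{-1/2}|\nabla W(t,\Phi_t(x))|^{3/2}\,dt\,dx .
\]
For $t\le\ell(x)^2$ we have $|\nabla W(t,\Phi_t(x))|\lesssim\eta\,\ell(x)^{-2}$. For $t\ge\ell(x)^2$ we use $t^{-1/2}|\nabla W|^{3/2}\le\eta^{-1/2}|\nabla W|^2+\eta^{3/2}t^{-2}$. It follows that
\begin{equation}\label{Vbound}
V\lesssim\eta\,(|\Gamma|+M+D).
\end{equation}

\medskip\noindent{\bf The bound on $M$.}
Let $x\in\cX$. By Lemma \ref{criterion}, either $\ell(x)^{-2}\lesssim\overline H(x)$, or $x$ belongs to
\[
E_R=\{x:|\Phi_t(x)-\Gamma(t)|\le7R\text{ for some }t\in[s,R^2]\}
\]
for a dyadic $R\sim\ell(x)$ with $\sqrt s\le R\le1/2$. Let $\zeta\in C_c^\infty(B_8)$ be nonnegative and equal to one on $B_7$. On $E_R$ the function $t\mapsto\zeta((\Phi_t(x)-\Gamma(t))/R)$ reaches the value one, so the sum of its initial value and its variation on $[s,R^2]$ is at least one. We integrate in $x$. Since $\Phi_t$ preserves area,
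\[
R^{-2}|E_R|\lesssim1+\sum_{t_i\le R^2}\min\Big(1,\frac{|y_i-y_{i-1}|}R\Big)+\int_s^{R^2}R^{-4/3}\|W(t)\|_{L^6}\,dt .
\]
The sum of this over $R$ is $O(1+|\Gamma|+V)$. By Lemma \ref{stopping} and \eqref{Hint}, we conclude that $M\lesssim1+|\Gamma|+D+V$. For small $\eta$ the terms $\eta^{2/5}M$ in $D$ and $\eta M$ in \eqref{Vbound} can be absorbed, and
\[
M\le C_0\,(1+|\Gamma|+\cN(\cF))
\]
with an absolute constant $C_0\ge1$. Take $C_*=2C_0$. Then \eqref{sparse} gives $M+D\lesssim1+Z+|\Gamma|$, and the theorem follows from \eqref{goal} and \eqref{Vbound}.
\end{proof}

\begin{corollary}\label{global}
If \eqref{sparse} holds, then $u$ is $e^{C\eta(1+Z)}$-controlled at $(1,x)$ for all $x$, and
\[
|\nabla^ju(t,x)|\le C_j\,(Z+\log(e/t))^{C_j}\,t^{-\frac{1+j}2},\qquad0<t\le1,\quad j\ge0 .
\]
\end{corollary}

\begin{proof}
For small $\eta$ the first claim follows from Theorem \ref{apriori} and Lemma \ref{envelope}. For the second, apply Theorem \ref{apriori} to the constant path at $x$ on $[t/2,1]$. Then use Lemma \ref{smoothing} at scale $\sqrt{t/2}$, and elliptic regularity at time $t$.
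\end{proof}

\section{Probabilistic estimates}\label{sec-prob}

We call a family of random variables \emph{moderate} if it is bounded in $L^{c/\eta}(\Omega)$, for some $c>0$ independent of $\eta$. The bound may depend on $\eta$, but not on $\eps$, on $\lambda$ or on the position in space-time. Products and fixed powers of moderate variables are moderate. We perform only finitely many such operations, so for small $\eta$ every moderate variable below has as many moments as we need.

\subsection{Bounds that are uniform in the mollification}
Let $n_0$ be an absolute constant such that every graded partition can be colored with $n_0$ colors, distinct neighbors having different colors. Put $\mu=3C_*$ and $p_0=e^{-2n_0\mu}$. These constants do not depend on $\eta$.

\begin{proposition}\label{induction}
If $\eta$ is small and $\eps\le\eps_0(\eta)$, the following hold for every $\lambda\in(0,1]$.
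\begin{enumerate}
\item[(a)] The solution $u^\lambda$ satisfies \eqref{sparse} with a random variable $Z$ such that $\E e^Z\le2$.
\item[(b)] The variables $\eps^{-1}t^{1/2+3\sigma}\|S(u^\lambda(t))\|_{H^{-2}}$, $0<t\le1$, are moderate.
\item[(c)] The solution $u^\lambda$ is tame with probability at least $1-p_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By induction we may assume (c) for all mollification scales in $[2\lambda,1]$. This assumption is empty if $\lambda>1/2$. Write $u=u^\lambda$.

(a) Fix a graded partition $\cF$ with $M$ squares. Suppose first that $\ell_Q\ge\lambda$. Restrict $\xi$ to $128Q$, regard this square as a torus, and solve \eqref{NS} there with the same $\eps$ and $\lambda$. The initial vorticity agrees with that of $u$ on $B(x_Q,40\ell_Q)$. After rescaling, the new solution has the law of $u^{\lambda/\ell_Q}$, so it is tame with probability at least $1-p_0$. When it is tame, $Q$ is good. Let $N$ be the number of squares for which it is not tame. Squares of the same color give independent events, so by H\"older's inequality
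\[
\E e^{2\mu N}\le(1+p_0e^{2n_0\mu})^M\le e^M .
\]

If $\ell_Q<\lambda$, let $\widetilde Y_Q=\|\ell_Q^2\,\omega(0,x_Q+\ell_Q\,\cdot)\|_{H^5(B_{41})}$. When $\widetilde Y_Q\le\eta^3$, this vorticity extends from $B_{40}$ to a function on $\T^2$ with mean zero and $H^5$ norm $O(\eta^3)$. The resulting solution stays $O(\eta^3)$ in $H^6$. It is therefore tame, and $Q$ is good. Consequently
\[
\cN(\cF)\le N+\eta^{-6}\Sigma^2,\qquad\Sigma^2=\sum_QY_Q^2+\sum_{\ell_Q<\lambda}\widetilde Y_Q^2 .
\]
We have $\E Y_Q^2\lesssim\eps^2$, because the embedding $L^2(B_{40})\subset H^{-2}(B_{40})$ is Hilbert-Schmidt. We have $\E\widetilde Y_Q^2\lesssim\eps^2$, because $\E|\nabla^j\omega(0,x)|^2\lesssim\eps^2\lambda^{-4-2j}$ for $j\le5$. Moreover $\Sigma$ is a seminorm of $\xi$, and $\Sigma(h)\lesssim\eps\|h\|_{L^2}$ by bounded overlap. So \eqref{borell} gives $\E\exp(c\Sigma^2/\eps^2)\le e^M$. For small $\eps$ we obtain $\E\exp(\mu(N+\eta^{-6}\Sigma^2))\le e^M$.

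A partition into $M$ squares is described by a forest with at most $4M/3$ vertices, each marked as subdivided or not. So there are at most $2^{4M/3}\le e^M$ of them. With $Z=\sup_{\cF}(N+\eta^{-6}\Sigma^2-\#\cF/C_*)_+$, we get
\[
\E e^{\mu Z}\le1+\sum_{M\ge1}e^{2M-3M}\le2 .
\]

(b) By (a) and Corollary \ref{global}, there is a moderate $A=C(1+Z)^Ce^{C\eta Z}$ such that
\begin{equation}\label{Abounds}
u\text{ is $A$-controlled at $(1,x)$ for all }x,\qquad|\nabla^ju|\le At^{-\frac{1+j}2-\sigma}\quad(j\le4).
\end{equation}
Let $u,u'$ correspond to two realizations $\xi,\xi'$. Corollary \ref{lipschitz} gives
\[
\|S(u(t))-S(u'(t))\|_{L^1}\lesssim A(\xi)^3A(\xi')^3\,\eps\,t^{-1/2-3\sigma}\|\xi-\xi'\|_{L^2}.
\]
The law of $u$ is invariant under translations and under the rotation by $\pi/2$, which changes the sign of $S$. Hence $\E S(u)=0$. Apply Lemma \ref{twopoint} to each Fourier coefficient of $S(u(t))$, and sum by Minkowski's inequality.

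(c) By (a), (b) and Markov's inequality, for small $\eps$ the event
\[
Z\le\log(4/p_0),\qquad\|u(0)\|_{-2}+\int_0^1\|S(u)\|_{-2}\,dt\le\sqrt\eps
\]
has probability at least $1-p_0$. We check that $u$ is tame on this event. Since $p_0$ is independent of $\eta$, Corollary \ref{global} shows that $u$ is $2$-controlled if $\eta$ is small. The same corollary gives the pointwise bounds in \eqref{tame} for $t\le t_1(\eta)$. For $t\ge t_1(\eta)$ it bounds $u(t)$ in $C^4$ independently of $\eps$, while $\|u(t)\|_{-5}\lesssim\sqrt\eps$ by Duhamel's formula. Interpolation gives \eqref{tame} for small $\eps$.
\end{proof}

By (b) and Duhamel's formula, $\sup_{t\le1}\|u^\lambda(t)\|_{-5}$ is moderate as well.

\subsection{Scale invariant bounds}
The bounds \eqref{Abounds} lose a factor $t^{-\sigma}$, because they are uniform over the torus. Near a given point there is no such loss.

\begin{proposition}\label{local}
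For $\lambda^2\le T\le1$ and $x_0\in\T^2$ there is a moderate $A$ such that $u^\lambda$ is $A$-controlled at $(T,x_0)$ and
\[
|\nabla^ju^\lambda(t,x)|\le A\,t^{-\frac{1+j}2}(T/t)^\sigma\varpi(x)^{-\sigma},\qquad t\le T,\quad j\le2 .
\]
\end{proposition}

\begin{proof}
Let $4^{-n-1}<T\le4^{-n}$. For $0\le k\le n$, restrict $\xi$ to the square of side $128\cdot2^{-k}$ centered at $x_0$, and let $u_{(k)}$ be the solution on this smaller torus. Thus $u_{(0)}=u:=u^\lambda$. After rescaling, $u_{(k)}$ has the law of $u^{2^k\lambda}$. Let $Z_k$ be its variable from Proposition \ref{induction}(a). We apply Proposition \ref{rigidity} to $u_{(k-1)}$ and $u_{(k)}$ at scale $2^{-k}$, and interpolate with \eqref{Abounds}. This gives moderate $A_k$ with
\[
t^{\frac{1+j}2}|\nabla^j(u_{(k-1)}-u_{(k)})|\le A_k(4^kt)^{\theta/3}\qquad\text{on }(0,4^{-k}]\times B(x_0,2^{-k}),\quad j\le2 .
\]
The variable $A_*=1+\sum_kA_k2^{-\theta(n-k)/3}$ is moderate, and summation yields
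\begin{equation}\label{chain}
t^{\frac{1+j}2}|\nabla^j(u-u_{(k)})|\le A_*2^{-\theta(n-k)/3}(t/T)^{\theta/3}\qquad\text{on }(0,T]\times B(x_0,2^{-k}).
\end{equation}
Take $k=n$ and use \eqref{Abounds} for $u_{(n)}$. This proves the pointwise bounds on $B(x_0,\sqrt T)$, with a moderate constant $A(x_0)$. The supremum of $\varpi(x)^\sigma A(x)$ over a grid of spacing comparable to $\sqrt T$ is again moderate, since $\varpi^{\sigma q}$ is uniformly summable over the grid when $q>2/\sigma$. This gives the pointwise bounds everywhere.

Now let $\Gamma$ be a path on $[s,T]$ ending at $x_0$, and let $J=J(\Gamma)$. The balls $B(\Gamma(t),\sqrt t)$ lie in $B(x_0,e^J\sqrt T)$. Choose $k=\max(0,\,n-\lceil C(J+\log A_*)\rceil)$ with $C$ large. Then either $u=u_{(k)}$, or \eqref{chain} applies along $\Gamma$ and gives $g^0_{u-u_{(k)}}\lesssim t^{-1}(t/T)^{\theta/3}$. We extend $\Gamma$ as a constant up to time $4^{-k}$ and apply Theorem \ref{apriori} to $u_{(k)}$:
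\[
\int_s^Tg_u^0(t,\Gamma)\,dt\lesssim1+\eta\,(Z_k+n-k+|\Gamma|)\lesssim1+\eta\,(Z_*+\log A_*+|\Gamma|).
\]
Here $Z_*=\max_k(Z_k-(n-k))$ satisfies $\E e^{Z_*}\lesssim1$. By Lemma \ref{envelope}, $u$ is $Ce^{C\eta Z_*}A_*^{C\eta}$-controlled at $(T,x_0)$.
\end{proof}

\section{Uniqueness of the limit}\label{sec-uniq}

From now on $\eta$ is fixed and constants may depend on it. They remain independent of $\eps$. Let $u=u^\lambda$, and let $\tilde u$ be the solution obtained from the same noise with a second mollifier at a scale $\tilde\lambda\le\lambda$. Put $w=u-\tilde u$, and write $w_{s,x}(t,y)=\sqrt s\,w(st,x+\sqrt s\,y)$.

\begin{theorem}\label{cauchy}
If $\eps$ is small enough, then for all $s\in(0,1]$ and $x\in\T^2$ the norm $F^*(s,x)$ of $w_{s,x}$ in $L^{40}([\frac12,1];L^\infty(B_1))$ satisfies
\[
\|F^*(s,x)\|_{L^{20}(\Omega)}\lesssim(\lambda^2/s)^{1/4}.
\]
\end{theorem}

\begin{proof}
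Let $F(s,x)$ be the norm of $w_{s,x}$ in $L^{40}([\frac14,1];H^{-2}(B_2))$, and let
\[
\Theta=\sup_{\lambda^2\le s\le1,\ x\in\T^2}(s/\lambda^2)^{1/4}\|F(s,x)\|_{L^{40}(\Omega)} .
\]
This is finite by Proposition \ref{local}. With $b=(u+\tilde u)/2$ we have $(\partial_t-\Delta)\curl w=2\nabla^2:S(b,w)$. For $-2\le k\le1$, interior maximal regularity and elliptic regularity improve a bound for $w_{s,x}$ in $L^{40}H^k$ to a bound in $L^{40}H^{k+1}$ on a smaller cylinder. Each step costs a constant times one plus the rescaled $L^\infty C^2$ norm of $b$. By Proposition \ref{local}, we get $F^*\le AF$ with moderate $A$ when $s\ge\lambda^2$. When $s<\lambda^2$, we bound $F^*$ directly by Proposition \ref{local} with $T=\lambda^2$. In both cases
\begin{equation}\label{Fstar}
\|F^*(s,x)\|_{L^{20}(\Omega)}\lesssim(1+\Theta)(\lambda^2/s)^{1/4}.
\end{equation}
It therefore suffices to prove that $\Theta\lesssim\eps(1+\Theta)$.

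Fix $T\in[\lambda^2,1]$ and $x_0$. Rescale so that $T=1$, and keep the letter $\lambda$ for the rescaled mollification scale. The torus becomes larger, and \eqref{Fstar} is unchanged. Define
\[
B^2=\int_0^1t^{1-6\sigma}\sup_x\big(\varpi^{1/2}|w(t,x)|^2\big)\,dt .
\]
For dyadic $s$, cover the torus by balls $B(x_i,\sqrt s)$ with bounded overlap. Then $\sum_i\varpi(x_i)^5\lesssim1/s$. We bound the supremum over $i$ by the $\ell^{10}$ norm, and use H\"older's inequality and \eqref{Fstar}:
\begin{equation}\label{EB}
\E B^2\lesssim\sum_ss^{1-6\sigma}\Big(\sum_i\varpi(x_i)^5\,\E F^*(s,x_i)^{20}\Big)^{1/10}\lesssim(1+\Theta)^2\lambda .
\end{equation}

Take two realizations $\xi,\xi'$ with $h=\xi-\xi'\in L^2$, and mark with a prime the objects built from $\xi'$. Let $A\ge1$ be a moderate variable that serves for both $u$ and $\tilde u$ in Proposition \ref{local}. Put $z=e^{t\Delta}(w(0)-w'(0))$. The Fourier transforms of the two mollifiers differ by $O(\min(1,\lambda|k|))$, so $\|z(t)\|_{L^2}\lesssim\eps(\lambda^2/t)^{1/4}\|h\|_{L^2}$. The field $w-w'-z$ solves \eqref{diff} with
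\[
G=2S(b,z)+2S(b-b',w').
\]
By Corollary \ref{lipschitz}, $\int\varpi^{1/2}|b-b'|^2\lesssim(AA')^3\eps^2t^{-4\sigma}\|h\|_{L^2}^2$. Proposition \ref{linear} with $\beta=3/2$ now gives
\[
\|w(t)-w'(t)\|_{L^2(B(x_0,2))}\lesssim\eps\,(AA')^2(\sqrt\lambda+B')\,\|h\|_{L^2},\qquad\tfrac14\le t\le1 .
\]
The unknown $w$ enters the right side only through $B'=B(\xi')$. This is why Lemma \ref{twopoint} can be applied without loss of integrability. The law of $w$ is translation invariant and its spatial mean vanishes, so $\E w=0$. By Lemma \ref{twopoint} and \eqref{EB},
\[
\|\langle w(t),\zeta\rangle\|_{L^{40}(\Omega)}\lesssim\eps(1+\Theta)\sqrt\lambda\,\|\zeta\|_{L^2},\qquad\zeta\in L^2(B(x_0,2)).
\]
The embedding of $L^2$ in $H^{-2}$ is Hilbert-Schmidt, so Minkowski's inequality gives $\|F(1,x_0)\|_{L^{40}(\Omega)}\lesssim\eps(1+\Theta)\sqrt\lambda$. In the original variables $\sqrt\lambda$ becomes $(\lambda^2/T)^{1/4}$. Hence $\Theta\lesssim\eps(1+\Theta)$, and $\Theta\le1$ for small $\eps$.
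\end{proof}

\section{Proof of the main theorems}\label{sec-main}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $0<\tau\le1/2$, and let $w$ be as in Section \ref{sec-uniq}. Theorem \ref{cauchy} gives $\E\int_\tau^1\|w\|_{L^\infty}^2\,dt\le C_\tau\lambda$. By \eqref{Abounds} and the equation, $|w|+|\partial_tw|\le C_\tau A$ on $[\tau,1]$ with $A$ moderate. Interpolation yields
\[
\E\sup_{[\tau,1]\times\T^2}|w|\le C_\tau\lambda^{1/3}.
\]
So $u^\lambda$ converges locally uniformly on $(0,1]\times\T^2$, in probability and almost surely along $\lambda=2^{-n}$, and the limit $u$ does not depend on the mollifier. The classical two-dimensional theory, started at $t=1$, extends the convergence to all positive times. The limit satisfies \eqref{duhamel} and is locally bounded, hence smooth.

By Proposition \ref{induction}(b), Duhamel's formula and Fatou's lemma,
\[
\E\sup_{0<t\le\tau}\|u(t)-\eps e^{t\Delta}\PP\xi\|_{H^{-3}}\lesssim\tau^{1/2-3\sigma}.
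\]
Thus $u(t)\to\eps\PP\xi$ in $H^{-3}$ almost surely.

Finally, $f+\eps\PP\xi=\eps\PP(\xi+f/\eps)$. By the Cameron-Martin theorem the laws of $\xi+f/\eps$ and $\xi$ are equivalent. Almost sure statements and convergence in probability therefore carry over to these data.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Consider squares $P\subset\R^2$, not necessarily dyadic, with any orientation, with side $128R$, and with center in $B_R$. Let $u_P$ be the solution of Theorem \ref{main1} on the torus $P$. Take two such squares with $R\le R'\le2R$. For small $\lambda$ their mollified initial vorticities agree on the ball of radius $30R$ concentric with $P$. Proposition \ref{rigidity}, \eqref{Abounds} and Fatou's lemma give a moderate $A$ with
\[
|u_P-u_{P'}|\le A\,t^{-1/2}(t/R^2)^\theta\qquad\text{on }(0,R^2]\times B_R .
\]
This is summable over dyadic $R$. Hence, as $R\to\infty$, the fields $u_P$ converge locally uniformly, in $L^2(\Omega)$, to a limit $u$ that does not depend on the choice of squares. It follows that the map $\xi\mapsto u$ commutes almost surely with each translation, rotation and scaling. The law of $\xi$ is invariant under these, and so is the law of $u$.

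By Proposition \ref{local}, the supremum of $t^{(1+j)/2}|\nabla^ju_P|$ over $[t/2,t]\times B(x,\sqrt t)$ is moderate for $j\le2$, uniformly in $P$, $x$ and $t\le R^2$. Lemma \ref{smoothing} then shows that $u$ is smooth in $x$. The kernels in \eqref{duhamel} are integrable, so \eqref{duhamel} passes to the limit by dominated convergence.

We turn to the initial data, and take $R=2^n$. By \eqref{chain}, on any unit ball and for $t\le1$, the mollified solution on $P$ differs by at most $At^{-1/2+\theta/3}$ from a mollified solution on a torus of period $128$. Together with \eqref{Abounds} and Proposition \ref{induction}(b), this bounds the expected $H^{-2}$ norm of its stress on that ball by $Ct^{-1+\theta/4}$. Duhamel's formula and the kernel bound give
\[
\E\sup_{0<t\le\tau}\|u_P(t)-e^{t\Delta}u_P(0)\|_{H^{-3}(B(x,1))}\lesssim\tau^{\theta/4},\qquad\tau\le1,
\]
uniformly in $P$ and $x$. For each Schwartz function $\zeta$, we have $\langle u_P(0),\zeta\rangle\to\langle\eps\PP\xi,\zeta\rangle$ in $L^2(\Omega)$. By Fatou's lemma the last bound holds for $u$, with $\eps\PP\xi$ in place of $u_P(0)$. So $u$ attains the initial data almost surely.

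The identities \eqref{law}, with finite constants, follow from the invariance in law of the pair $(u,u_0)$. If $c_1(\eps)=0$, then $u=0$, which contradicts the initial condition. If $c_2(\eps)=0$, then $z=e^{t\Delta}u_0$ solves \eqref{vort}, so that $z\cdot\nabla\curl z=0$. But at a fixed point $(z,\nabla\curl z)$ is a nondegenerate Gaussian vector in $\R^4$, because the four symbols $k_1,k_2,k_1|k|^2,k_2|k|^2$ are linearly independent. So this product is almost surely nonzero, and $c_2(\eps)>0$.

Finally, the solution on $\T^2$, rescaled by \eqref{scaling} with $\mu=\sqrt t$, has the law of $u_P$ with $R=t^{-1/2}$. The asymptotic form of \eqref{law} on $\T^2$ therefore follows from the convergence in $L^2(\Omega)$ proved above.
\end{proof}

\end{document}
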